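\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\bq}{\mathbf q}\newcommand{\fa}{\mathfrak a}
\begin{document}
\title[Linear forms in logarithms: a short proof]{Linear forms in logarithms of rational numbers:\\
a short proof by simultaneous approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
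\subjclass[2020]{Primary 11J86; Secondary 11J13, 11J82}
\keywords{Linear forms in logarithms, simultaneous approximation, zero estimates}

\begin{abstract}
Let $a_1,\dots,a_n$ be multiplicatively independent positive rationals. G.~V.~Chudnovsky recently
proved that
\[
|h_0+h_1\log a_1+\dots+h_n\log a_n|\ \ge\ C\,\big(\max_j|h_j|\big)^{-n-\eps}
\]
for all nonzero integer vectors $(h_0,\dots,h_n)$, with an ineffective $C=C(a,\eps)>0$. We give a
short and self-contained proof. We show that the simultaneous approximation exponent of the
logarithms is $1/n$ and then apply transference. This needs one multiplicative coordinate, whatever
the value of $n$, and no induction on $n$. The interpolation determinant is replaced by an auxiliary
polynomial from the box principle. The geometric interpolation theorem is replaced by a zero estimate
that follows from the chain rule, the Nullstellensatz and division with remainder.
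\end{abstract}
\maketitle

\noindent\textit{Contribution and source attribution.}
Theorem~\ref{main} is due to Chudnovsky \cite{C}, and its case $n=1$ to Liu, Jiang and Zhang
\cite{LJZ}. The contribution of this paper is the proof. Its framework, with many additive variables
carrying approximations of very different sizes, is that of OpenAI's work on $\pi$ \cite{OAI}. No
result of these papers is assumed. Section~\ref{sec:new} describes the differences, and
Section~\ref{sec:credit} gives the origin of each borrowed idea.

\section{Results}\label{sec:results}

\subsection{The theorem}
Throughout, $n\ge1$ and $a_1,\dots,a_n$ are positive rational numbers that are
\emph{multiplicatively independent}: the products $a^J=a_1^{J_1}\cdots a_n^{J_n}$, $J\in\Z^n$, are
pairwise distinct. We put $\lambda_j=\log a_j$ and $\lambda=(\lambda_1,\dots,\lambda_n)$.

\begin{theorem}\label{main}
For each $\eps>0$ there exists $C>0$ such that every nonzero $(h_0,\dots,h_n)\in\Z^{n+1}$ satisfies
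\begin{equation}\label{eq:main}
|h_0+h_1\lambda_1+\dots+h_n\lambda_n|\ \ge\ C\,\max(|h_0|,\dots,|h_n|)^{-n-\eps}.
\end{equation}
\end{theorem}

We deduce it from the dual statement. For $x\in\R^n$ let $\|x\|$ be the distance from $x$ to $\Z^n$
in the maximum norm.

\begin{theorem}\label{sim}
If $\mu>1/n$, then $\|q\lambda\|\le q^{-\mu}$ holds for only finitely many integers $q\ge1$.
\end{theorem}

\subsection{Context}
Dirichlet's box principle shows that the exponents $n$ and $1/n$ cannot be lowered. Baker's method
\cite{Ba} gives effective bounds, but with an exponent that depends on the $a_j$. After the proof in
\cite{OAI} that $\pi$ has irrationality exponent $2$, the same was shown for $\log a$ in
\cite{LJZ,L}. Homogeneous forms in two logarithms were treated in \cite{L}, and Theorem~\ref{main}
followed in \cite{C}, where Theorem~\ref{sim} is noted as an equivalent form. Extensions to algebraic
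numbers are in \cite{G,CC}.

These papers compare two bounds for an interpolation determinant. The determinant is nonzero by an
interpolation theorem that rests on multiplicity estimates, a curve inequality, ampleness on a blow-up
and Serre vanishing. In \cite{C} that theorem is needed on $\mathbb G_m^n\times\mathbb G_a^m$. The
proof there also needs approximations in general position and two inductions, which start from the
results of \cite{L}.

\subsection{Structure of the proof}
Section~\ref{sec:sel} reduces Theorem~\ref{main} to Theorem~\ref{sim}. Suppose that the latter fails,
and take $m$ exceptional denominators $q_1,\dots,q_m$ of rapidly increasing size. The curve
\[
z\longmapsto(e^z,\,q_1z,\dots,q_mz)
\]
then passes very close to a rational point at each of the $K^n$ arguments $z=J\cdot\lambda$,
$J\in\{0,\dots,K-1\}^n$. We construct an integer polynomial $P$ that is small along the curve,
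together with many of its derivatives. An arithmetic lower bound (Section~\ref{sec:ar}) and an
analytic upper bound (Section~\ref{sec:an}) force $P$ to vanish to high order at the rational points.
For suitable parameters (Section~\ref{sec:par}) this contradicts a zero estimate, which is stated in
Section~\ref{sec:zero} and proved in Sections~\ref{sec:arc} and~\ref{sec:div}.

\subsection{What is new relative to \texorpdfstring{\cite{C}}{[C]}}\label{sec:new}
\begin{enumerate}[leftmargin=2em]
\item \emph{Simultaneous approximation comes first.} The number $n$ then affects only the count
  $K^n$ of the points. The further torus coordinates, general position and both inductions are not
  needed, and $n=1$ is not a separate case.
\item \emph{The zero estimate is elementary.} Its main step, Lemma~\ref{lem:arc}, uses the chain rule
  to trade a derivative in one variable for cheaper derivatives in the preceding ones. No
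  intersection theory or cohomology is used.
\item \emph{There is no determinant.} We use the curve $(e^z,q_1z,\dots,q_mz)$ in place of
  $(e^z,z,\dots,z)$ and arrange that the $q_i$ are divisible by all small integers. The additive
  coordinates then contribute no denominators, and a single auxiliary polynomial suffices.
\end{enumerate}

\subsection{Conventions}
Multi-indices have entries in $\Z_{\ge0}$, and $|\gamma|$, $\gamma!$, $\binom\gamma\alpha$,
$X^\gamma$ have their usual meanings. Besides basic algebra and complex analysis we use four classical
facts.
\begin{enumerate}[label=(\Alph*),leftmargin=2.4em]
\item\label{mink} \emph{Minkowski's theorem} \cite[Appendix~B]{Ca}. Let $\ell_0,\dots,\ell_n$ be real
  linear forms in $n+1$ variables, and let $r_0,\dots,r_n>0$ with
  $r_0\cdots r_n=|\det(\ell_0,\dots,\ell_n)|$. Then some nonzero integer vector satisfies
  $|\ell_0|\le r_0$ and $|\ell_j|<r_j$ for $j\ge1$.
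\item\label{cheb} \emph{Chebyshev's bound} \cite[Theorem~414]{HW}. For an absolute constant $c_0$ and
  all $x\ge0$, the least common multiple of the positive integers $\le x$ is at most $e^{c_0x}$.
\item\label{null} \emph{The Nullstellensatz.} A proper ideal of a polynomial ring in finitely many
  variables over a field has a zero in a finite extension of that field.
\item\label{count} \emph{Lattice points.} For fixed $v_1,\dots,v_d>0$, the number of
  $\gamma\in\Z_{\ge0}^d$ with $v\cdot\gamma\le r$ is asymptotic to $r^d/(d!\,v_1\cdots v_d)$ as
  $r\to\infty$. The same holds for $v\cdot\gamma<r$.
\end{enumerate}

\section{Reduction and selection}\label{sec:sel}

\subsection{Good denominators}

\begin{definition}
An integer $q\ge1$ is \emph{$\mu$-good} if $\|q\lambda\|\le q^{-\mu}$.
\end{definition}

The next lemma is a case of Khintchine's transference principle \cite[Chapter~V]{Ca}. We include the
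standard argument.

\begin{lemma}\label{lem:transfer}
Theorem~\ref{sim} implies Theorem~\ref{main}.
\end{lemma}
\begin{proof}
Fix $\mu>1/n$ so close to $1/n$ that $\nu:=1-(n-1)\mu>0$ and $n\mu/\nu\le n+\eps$. We have
$\|q\lambda\|\ne0$ for all $q\ge1$, since otherwise every multiple of $q$ would be $\mu$-good. So
Theorem~\ref{sim} gives $C_\mu\in(0,1]$ with $\|q\lambda\|\ge C_\mu q^{-\mu}$ for all $q\ge1$.

Let $h=(h_1,\dots,h_n)$ and $\Lambda=h_0+h\cdot\lambda$. If $h=0$, then $|\Lambda|\ge1$. Otherwise
we may assume that $B:=\max_{j\ge1}|h_j|=|h_n|$. Define $\rho\in(0,1)$ and $Q$ by
\[
(n+1)\rho^{\nu}=C_\mu B^{-\mu},\qquad Q=B\rho^{1-n},\qquad\text{so that}\quad C_\mu Q^{-\mu}=(n+1)\rho .
\]
By \ref{mink} there is a nonzero $(q,p)\in\Z\times\Z^n$ with
\[
0\le q\le Q,\qquad|q\lambda_j-p_j|<\rho\quad(1\le j<n),\qquad|h_0q+h\cdot p|<1 .
\]
The last condition means $h_0q+h\cdot p=0$. If $q=0$, these conditions give $p=0$; so $q\ge1$. From
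$\sum_jh_j(q\lambda_j-p_j)=q\Lambda$ we get $|q\lambda_n-p_n|\le(n-1)\rho+Q|\Lambda|/B$. Hence
\[
(n+1)\rho\le\|q\lambda\|\le n\rho+\rho^{1-n}|\Lambda|,
\]
and $|\Lambda|\ge\rho^n\ge\big(C_\mu/(n+1)\big)^{n/\nu}B^{-n-\eps}$.
\end{proof}

\subsection{Divisible denominators}

\begin{lemma}\label{lem:sel}
Let $0<\mu<\mu'$, and suppose that infinitely many integers are $\mu'$-good. Then for every
sufficiently large real $w_0$ there are infinitely many $\mu$-good integers $q$ that are divisible by
all positive integers $s\le(\log q)/w_0$.
\end{lemma}
\begin{proof}
Take $w_0$ so large that $\rho=2c_0/w_0$ satisfies $\rho\le1$ and $\mu(1+\rho)\le\mu'-\rho$. Let $q'$
be $\mu'$-good, let $d$ be the least common multiple of the positive integers $\le2(\log q')/w_0$,
and put $q=dq'$. By \ref{cheb}, $d\le q'^{\rho}$. Thus $q'\le q\le q'^{1+\rho}\le q'^2$, which gives
the divisibility, and $\|q\lambda\|\le d\,\|q'\lambda\|\le q'^{\rho-\mu'}\le q^{-\mu}$.
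\end{proof}

\section{The zero estimate}\label{sec:zero}

\subsection{Weights and the chart}
In Sections~\ref{sec:zero}--\ref{sec:div} we fix $m\ge1$, a vector
$\bq=(q_1,\dots,q_m)\in(\C^\times)^m$ and real weights $0<w_0\le w_1\le\dots\le w_m$. Put
\[
w\cdot\gamma=\sum_{i=1}^mw_i\gamma_i,\qquad\sigma=\sum_{i=1}^m\frac{w_{i-1}}{w_i}.
\]
Let $\cP=\C[Y,X_1,\dots,X_m]$, and let $\cP(L,H)$ be the span of the monomials $Y^hX^\gamma$ with
$h\le L$ and $w\cdot\gamma\le H$. We allow $L=\infty$.

In $\cS=\C[[t,u_1,\dots,u_m]]$ the monomial $t^\ell u^\beta$ has \emph{weight}
$w_0\ell+w\cdot\beta$. The \emph{order} $\ord F$ of $F\in\cS$ is the least weight of a monomial
occurring in $F$, with $\ord0=\infty$. Orders add under multiplication. The operators $\partial_t$ and
$\partial_{u_i}$ lower the order by at most $w_0$ and $w_i$ respectively.

A \emph{center} is a point $c=(y,x)\in\C^\times\times\C^m$. The \emph{expansion} of $P\in\cP$ at $c$ is
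\[
P_c=P\big(y(1+t),\ x+\bq\log(1+t)+u\big)\in\cS ,
\]
and we write $\ord_cP=\ord P_c$. The derivations
\[
\partial_i=\partial/\partial X_i,\qquad D=Y\,\partial/\partial Y+\sum_{i=1}^mq_i\partial_i
\]
commute and preserve $\cP(L,H)$. We have $(DP)_c=(1+t)\partial_tP_c$ and
$(\partial_iP)_c=\partial_{u_i}P_c$. Therefore
\begin{equation}\label{loss}
\ord_cD^\ell\partial^\beta P\ \ge\ \ord_cP-(w_0\ell+w\cdot\beta).
\end{equation}

\subsection{The statement}

\begin{theorem}\label{zero}
Let $0<\theta\le1$ and $0<L,H<\infty$. Let $c_1,\dots,c_N$ be centers whose first coordinates are
pairwise distinct. If a nonzero $P\in\cP(L,H)$ has order at least $(\theta+\sigma)H$ at each of them,
then
\[
N\theta^{m+1}H\ \le\ (m+1)\,w_0L .
\]
\end{theorem}

\section{The arc inequality}\label{sec:arc}

\subsection{Order along an arc}

\begin{lemma}\label{lem:arc}
Let $\phi=(\phi_1,\dots,\phi_m)\in\C[[t]]^m$ with $\phi_i'(0)\ne0$ for all $i$. Every nonzero
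$f\in\C[X_1,\dots,X_m]$ satisfies
\[
\ord f\big(\phi(t)+u\big)\ \le\ \sum_{i=1}^mw_{i-1}\deg_{X_i}f .
\]
\end{lemma}
\begin{proof}
Write $v(f)$ for the left side. Suppose that $f$ involves only $X_1,\dots,X_j$. For
$F=f(\phi(t)+u)$ the chain rule gives
\[
\phi_j'(t)\,\partial_{u_j}F=\partial_tF-\sum_{i<j}\phi_i'(t)\,\partial_{u_i}F .
\]
The right side has order at least $\ord F-w_{j-1}$, and $\phi_j'$ is a unit. Hence
\[
v(f)\le v(\partial_jf)+w_{j-1}.
\]
Applying this $d=\deg_{X_j}f$ times, we get $v(f)\le v(\partial_j^df)+w_{j-1}d$. The polynomial
$\partial_j^df$ is nonzero, involves only $X_1,\dots,X_{j-1}$, and has no larger degree than $f$ in
any variable. The lemma follows by induction on $j$, since $v$ vanishes on nonzero constants.
\end{proof}

\subsection{Elimination of the additive coordinates}

\begin{proposition}\label{prop:elim}
Let $P\in\cP(L,H)$ be nonzero. The ideal of $\cP$ generated by the polynomials
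\begin{equation}\label{gens}
D^\ell\partial^\beta P,\qquad w_0\ell+w\cdot\beta\le\sigma H,
\end{equation}
contains a nonzero element of $\C[Y]$.
\end{proposition}
\begin{proof}
Suppose not. Then the polynomials \eqref{gens} generate a proper ideal of $\C(Y)[X_1,\dots,X_m]$. By
\ref{null} they have a common zero in a finite extension of $\C(Y)$. Choose a branch of a primitive
element of this extension on a small disc $U\subset\C^\times$. Shrinking $U$, we obtain holomorphic
algebraic functions $x(y)=(x_1(y),\dots,x_m(y))$ on $U$ such that all the polynomials \eqref{gens}
vanish at $(y,x(y))$ for every $y\in U$.

The logarithm is not an algebraic function and $q_i\ne0$, so none of the functions $q_i-yx_i'(y)$
vanishes identically. Choose $y_0\in U$ at which they are all nonzero and for which
$f(X)=P(y_0,X)$ is not the zero polynomial.

For $y\in U$, Taylor's formula reads
\[
P\big(ye^t,\ x(y)+\bq t+u\big)=\sum_{\ell,\beta}\frac{t^\ell u^\beta}{\ell!\,\beta!}\,
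(D^\ell\partial^\beta P)\big(y,x(y)\big),
\]
and the terms of weight at most $\sigma H$ vanish identically in $y$. Substitute $y=y_0e^{-t}$. The
left side becomes $f(\phi(t)+u)$, where $\phi(t)=x(y_0e^{-t})+\bq t$. On the right, each remaining
term becomes a monomial of weight greater than $\sigma H$ times a power series in $t$. So
$\ord f(\phi(t)+u)>\sigma H$.

However, $\phi_i'(0)=q_i-y_0x_i'(y_0)\ne0$ and $\deg_{X_i}f\le H/w_i$ for all $i$. By
Lemma~\ref{lem:arc} this order is at most $\sigma H$, a contradiction.
\end{proof}

\section{From the arc inequality to the zero estimate}\label{sec:div}

Let $c_1,\dots,c_N$ be as in Theorem~\ref{zero}. For $r\ge0$ let $\cS_r$ be the ideal of series of
order at least $r$, and let $\fa(r)$ be the ideal of polynomials of order at least $r$ at every $c_J$.
Expansion at the centers embeds $\cP/\fa(r)$ in $(\cS/\cS_r)^N$.

\begin{lemma}\label{lem:crt}
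The expansion map $\cP(\infty,r)\to(\cS/\cS_r)^N$ is surjective. Consequently
\[
\cP=\cP(\infty,r)+\fa(r),\qquad\dim\cP/\fa(r)=N\dim\cS/\cS_r .
\]
\end{lemma}
\begin{proof}
Fix one center $c_J=(y,x)$, a monomial $t^\ell u^\beta$ of weight less than $r$, and an integer
$M\ge r/w_0$. The first coordinates of the centers are distinct. So the Chinese remainder theorem gives
$v_0,\dots,v_m\in\C[Y]$ such that
\[
v_0\big(y(1+t)\big)\equiv t^\ell,\qquad v_i\big(y(1+t)\big)\equiv x_i+q_i\log(1+t)\pmod{t^M},
\]
and $v_0$ has a zero of multiplicity at least $M$ at the first coordinate of every other center. The
polynomial $v_0(Y)\prod_{i\ge1}(X_i-v_i(Y))^{\beta_i}$ lies in $\cP(\infty,r)$. Modulo $t^M$ its
expansion is $t^\ell u^\beta$ at $c_J$ and $0$ at the other centers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zero}]
Put $\fa_k=\fa(k\theta H)$, and let $Q_1,\dots,Q_s$ be the polynomials \eqref{gens}. They lie in
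$\cP(L,H)$, and by \eqref{loss} they lie in $\fa_1$. By Proposition~\ref{prop:elim} their ideal contains
a nonzero $g\in\C[Y]$. We claim that
\begin{equation}\label{span}
\cP=\cP(kL+\deg g,\ kH)+\fa_k\qquad(k=0,1,2,\dots).
\end{equation}
For $k=0$ this holds because $\fa_0=\cP$. Let $k\ge1$ and $F\in\cP$. By Lemma~\ref{lem:crt}, and
because $\theta\le1$, we may change $F$ modulo $\fa_k$ so that $F\in\cP(\infty,kH)$. Divide the
coefficient of each $X^\gamma$ in $F$ by $g$, with remainder. Since $g\in(Q_1,\dots,Q_s)$, this gives
\[
F=F_0+\sum_{j=1}^sQ_jF_j,\qquad F_0\in\cP(\deg g,\,kH),\qquad F_1,\dots,F_s\in\cP .
\]
As $Q_j\fa_{k-1}\subset\fa_k$, the class of $F$ modulo $\fa_k$ depends only on the classes of
$F_1,\dots,F_s$ modulo $\fa_{k-1}$. By induction we may therefore take them in
$\cP((k-1)L+\deg g,\,(k-1)H)$. This proves \eqref{span}.

Now compare dimensions in \eqref{span} as $k\to\infty$. By Lemma~\ref{lem:crt} and \ref{count},
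\[
N\,\frac{(k\theta H)^{m+1}}{(m+1)!\,w_0w_1\cdots w_m}\ \le\ (1+o(1))\,kL\,\frac{(kH)^m}{m!\,w_1\cdots w_m}.
\]
The limit of this inequality is the assertion.
\end{proof}

\section{The centers and the arithmetic lower bound}\label{sec:ar}

\subsection{The setting of Sections \ref{sec:ar} and \ref{sec:an}}\label{sec:setting}
Fix real numbers $\mu>0$, $A,\theta\in(0,1)$ and $\eta\in(0,\frac16]$, and integers $m,K\ge1$. Let $b_j$
be the denominator of $a_j$, and put
\[
R=K\Big(1+\sum_{j=1}^n\big(|\lambda_j|+\log b_j\big)\Big).
\]
Let $q_1\le\dots\le q_m$ be $\mu$-good integers, put $w_i=\log q_i$, and let $0<w_0\le w_1$. We use the
notation of Section~\ref{sec:zero} for these data, and we assume:
\begin{gather}
\mu(A-\theta-\eta)\ge1-A+10\eta,\label{c1}\\
20RA^m<\eta^2,\label{c2}\\
\eta w_0\ge1,\qquad\eta w_1\ge\log(6nR),\label{c3}\\
s\mid q_i\quad\text{for all integers }s\text{ with }1\le s\le w_i/w_0\qquad(1\le i\le m).\label{c4}
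\end{gather}
These conditions will be met in Section~\ref{sec:par}. The integer $H$ is taken large in terms of all
these data, and
\[
L=\eta H/R .
\]
Choose $p_i\in\Z^n$ such that every coordinate of $q_i\lambda-p_i$ has absolute value at most
$q_i^{-\mu}$. The centers are
\begin{equation}\label{centers}
c_J=(a^J,x_J),\qquad x_J=(J\cdot p_1,\dots,J\cdot p_m)\in\Z^m,\qquad J\in\{0,\dots,K-1\}^n .
\end{equation}
Their first coordinates are distinct by multiplicative independence.

\subsection{The arithmetic lower bound}

\begin{proposition}\label{prop:lower}
Let $P\in\cP(L,H)$ have integer coefficients, and let $\Delta\ne0$ be the coefficient of a monomial of
least weight occurring in $P_{c_J}$. Then $|\Delta|\ge e^{-\eta H}$.
\end{proposition}
\begin{proof}
By \eqref{c4} the polynomials
\[
G_i(t)=q_i\sum_{1\le s\le w_i/w_0}(-1)^{s-1}\frac{t^s}s
\]
have integer coefficients. The series $G_i(t)-q_i\log(1+t)$ has order greater than $w_i$. Adding it to
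$u_i$, for every $i$, therefore leaves the terms of least weight of $P_{c_J}$ unchanged. So $\Delta$ is
also a coefficient of
\[
P\big(a^J(1+t),\ x_J+G(t)+u\big).
\]
This polynomial has integer coefficients after multiplication by
$\big(\prod_jb_j^{J_j}\big)^{\lfloor L\rfloor}$, which is at most $e^{RL}=e^{\eta H}$.
\end{proof}

\section{The analytic upper bound}\label{sec:an}

\subsection{Growth}
Let $\mathcal N=\dim\cP(L,H)$. For large $H$ we have $\mathcal N<e^{\eta H}$, by \ref{count}. By
\eqref{c3},
\begin{equation}\label{small}
(6nR)^{|\gamma|}\le e^{\eta H}\qquad\text{whenever }w\cdot\gamma\le H .
\end{equation}
To $P=\sum\xi_{h,\gamma}Y^hX^\gamma\in\cP(L,H)$ we attach the entire functions
\[
f_\alpha(z)=\frac1{\alpha!}(\partial^\alpha P)(e^z,\bq z)
=\sum_{h}\sum_{\gamma\ge\alpha}\xi_{h,\gamma}\binom\gamma\alpha\bq^{\gamma-\alpha}z^{|\gamma-\alpha|}e^{hz}.
\]
They vanish when $w\cdot\alpha>H$. Suppose that all $|\xi_{h,\gamma}|\le e^{\eta H}$, and let
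$|z|\le3R$. In each term,
\[
\binom\gamma\alpha|z|^{|\gamma-\alpha|}\le(6R)^{|\gamma|}\le e^{\eta H},\qquad
\bq^{\gamma-\alpha}\le e^{H-w\cdot\alpha},\qquad|e^{hz}|\le e^{3\eta H}.
\]
There are at most $\mathcal N$ terms, so
\begin{equation}\label{growth}
|f_\alpha(z)|\le e^{H-w\cdot\alpha+6\eta H}\le e^{2H}\qquad(|z|\le3R).
\end{equation}

\subsection{The auxiliary polynomial}

\begin{lemma}\label{lem:aux}
For large $H$ there is a nonzero $P\in\cP(L,H)$, with integer coefficients of absolute value at most
$e^{\eta H}$, such that
\begin{equation}\label{aux}
|f_\alpha(z)|\le e^{-H}\qquad\text{for }w\cdot\alpha\le AH,\ \ |z|\le R .
\end{equation}
\end{lemma}
\begin{proof}
For $P$ with real coefficients write $f_\alpha(Rz)=\sum_{s\ge0}\tau_{\alpha,s}z^s$. The
$\tau_{\alpha,s}$ are real and depend linearly on $P$. If the coefficients of $P$ are at most
$e^{\eta H}$ in absolute value, then \eqref{growth} and Cauchy's inequality give
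$|\tau_{\alpha,s}|\le3^{-s}e^{2H}$.

Let $\mathcal M$ be the number of pairs $(\alpha,s)$ with $w\cdot\alpha\le AH$ and $0\le s<4H$. By
\ref{count} and \eqref{c2}, $\mathcal M/\mathcal N\to4RA^m/\eta<\eta/5$. So $5\mathcal M<\eta\mathcal N$
for large $H$. The cube $[-e^{2H},e^{2H}]^{\mathcal M}$ can be covered by at most $e^{5H\mathcal M}$ cubes
of side $e^{-2H}$. On the other hand, more than $e^{\eta H\mathcal N}$ elements of $\cP(L,H)$ have
integer coefficients in $[0,e^{\eta H}]$. For two of them the vectors $(\tau_{\alpha,s})$ lie in the same
small cube.

Their difference $P$ is nonzero, has integer coefficients bounded by $e^{\eta H}$, and satisfies
$|\tau_{\alpha,s}|\le e^{-2H}$ for the $\mathcal M$ pairs. For $w\cdot\alpha\le AH$ and $|z|\le R$ it
follows that
\[
|f_\alpha(z)|\le4He^{-2H}+e^{2H}\sum_{s\ge4H}3^{-s}\le(4H+2)e^{-2H}\le e^{-H}.\qedhere
\]
\end{proof}

\subsection{The expansion at a center}

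\begin{proposition}\label{prop:upper}
Let $H$ be large and let $P$ be as in Lemma~\ref{lem:aux}. For every center \eqref{centers}, each
monomial $t^\ell u^\beta$ of weight at most $(\theta+\eta)H$ has in $P_{c_J}$ a coefficient of absolute
value less than $e^{-\eta H}$.
\end{proposition}
\begin{proof}
Put $\delta=x_J-(J\cdot\lambda)\bq$, so that $|\delta_i|\le nKe^{-\mu w_i}$. With
$z=J\cdot\lambda+\log(1+t)$ we have $P_{c_J}=P(e^z,\bq z+\delta+u)=\sum_\alpha f_\alpha(z)(\delta+u)^\alpha$.
The coefficient of $u^\beta$ is therefore
\begin{equation}\label{row}
\sum_{\alpha\ge\beta,\ w\cdot\alpha\le H}\binom\alpha\beta\,\delta^{\alpha-\beta}f_\alpha(z).
\end{equation}
Let $|t|\le\frac12$. Then $|z|\le K\sum_j|\lambda_j|+\log2\le R$. By \eqref{small},
\[
\Big|\binom\alpha\beta\delta^{\alpha-\beta}\Big|\le(2nK)^{|\alpha|}e^{-\mu\,w\cdot(\alpha-\beta)}
\le e^{\eta H-\mu\,w\cdot(\alpha-\beta)} .
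\]
If $w\cdot\alpha\le AH$, then by \eqref{aux} the corresponding term of \eqref{row} is at most
$e^{\eta H-H}\le e^{-3\eta H}$ in absolute value. If $w\cdot\alpha>AH$, then
$w\cdot(\alpha-\beta)\ge(A-\theta-\eta)H$, and by \eqref{growth} and \eqref{c1} the term is at most
\[
\exp\Big(\big(1-A+7\eta-\mu(A-\theta-\eta)\big)H\Big)\le e^{-3\eta H}.
\]
The number of terms is at most $\mathcal N<e^{\eta H}$, so \eqref{row} is less than $e^{-2\eta H}$ in
absolute value on $|t|\le\frac12$. By Cauchy's inequality its coefficient of $t^\ell$ is less than
$2^\ell e^{-2\eta H}$ in absolute value. Finally, $\theta+\eta<1$ by \eqref{c1}, so
$\ell\le H/w_0\le\eta H$ by \eqref{c3}.
\end{proof}

\section{Parameters and the end of the proof}\label{sec:par}

\subsection{The balance}

\begin{lemma}\label{lem:balance}
If $\mu>1/n$, there are $A,\theta\in(0,1)$, $\eta\in(0,\frac16]$ and $\kappa>1$ that satisfy \eqref{c1} and
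\[
\kappa A<1<\kappa^{n+1}\theta .
\]
\end{lemma}
\begin{proof}
As $A\to1$, the quotient $(A-A^{n+1})/(1-A)=A+\dots+A^n$ tends to $n>1/\mu$. Fix $A\in(0,1)$ with
$\mu(A-A^{n+1})>1-A$. Then \eqref{c1} holds for $\theta$ slightly larger than $A^{n+1}$ and $\eta$ small.
Take any $\kappa$ with $\theta^{-1/(n+1)}<\kappa<1/A$.
\end{proof}

\subsection{Proof of Theorems \ref{sim} and \ref{main}}
Suppose that infinitely many integers are $\mu'$-good for some $\mu'>1/n$. Fix $\mu$ with
$1/n<\mu<\mu'$, and make the following choices in turn.
\begin{enumerate}[leftmargin=2em]
\item Take $A,\theta,\eta,\kappa$ from Lemma~\ref{lem:balance}.
\item Take $w_0\ge1/\eta$ large enough for Lemma~\ref{lem:sel}.
\item Put $K=\lceil\kappa^m\rceil$. As $m\to\infty$, $KA^m$ tends to $0$ and $K^{n+1}\theta^m$ grows
  exponentially. Since $R/K$ is constant, we can fix $m$ such that \eqref{c2} holds and
  \begin{equation}\label{big}
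  K^{n+1}\theta^{m+1}>(m+1)w_0 .
  \end{equation}
\item Take $q_1,\dots,q_m$ successively among the integers given by Lemma~\ref{lem:sel}, so large that
  $\eta w_1\ge\log(6nR)$ and $\eta w_i\ge mw_{i-1}$ for $1\le i\le m$. Then \eqref{c3} and \eqref{c4}
  hold, and $\sigma\le\eta$.
\item Take $H$ large, and take $P$ from Lemma~\ref{lem:aux}.
\end{enumerate}
If $P$ had order at most $(\theta+\eta)H$ at some center $c_J$, then Propositions~\ref{prop:lower}
and~\ref{prop:upper} would give contradictory bounds for a coefficient of least weight. So $P$ has order
greater than $(\theta+\eta)H\ge(\theta+\sigma)H$ at all $K^n$ centers. Theorem~\ref{zero} now gives
\[
K^n\theta^{m+1}H\le(m+1)w_0\,\frac{\eta H}R\le(m+1)w_0\,\frac HK ,
\]
which contradicts \eqref{big}. This proves Theorem~\ref{sim}, and Theorem~\ref{main} follows by
Lemma~\ref{lem:transfer}. \qed

\section{Remarks}\label{sec:rem}

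\subsection{What is taken from earlier work}\label{sec:credit}
The following ideas come from \cite{OAI}: one additive variable for each approximation, weighted
simplices of monomials, the logarithmic chart with its derivations, the truncation of the logarithm,
the division of the indices $\alpha$ at $w\cdot\alpha=AH$, and parameters that are exponential in $m$.
Centers with distinct multiplicative coordinates appear in \cite{LJZ}, and Theorem~\ref{zero} is a
zero-estimate counterpart of the interpolation theorem proved there. Centers indexed by a box of
exponents are used in \cite{G,CC} to deal with algebraic conjugates.

Separated degrees go back to Dyson \cite{Dy} and Roth \cite{Ro}; Lemma~\ref{lem:arc} plays the part of
Roth's lemma. Ideals generated by derivatives are a standard tool in zero estimates \cite{Ph}. A division
argument of the kind used in Section~\ref{sec:div} appears, for weighted jets in another problem, in
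\cite[Section~10.1]{Bu}, and no novelty is claimed for that step. Auxiliary functions that are made small
by the box principle, as in Lemma~\ref{lem:aux}, are due to Waldschmidt \cite{Wa}.

\subsection{Scope}
Lemma~\ref{lem:crt} needs centers with distinct first coordinates. The argument therefore does not
recover the theorem of \cite{OAI} on $\pi$, where all centers lie in $Y=1$. Unlike the proof in \cite{C},
the present proof has not been checked in a proof assistant.

\subsection{Ineffectivity}
As in Roth's theorem, the argument excludes a long and rapidly increasing chain of good denominators,
but it does not bound any single one. So $C_\mu$ in Lemma~\ref{lem:transfer}, and with it the constant
$C$ in \eqref{eq:main}, is ineffective, as it is in \cite{C}.

\begin{thebibliography}{OAI}
\bibitem[Ba]{Ba} A.~Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.
\bibitem[Bu]{Bu} \emph{An explicit height bound for integer B\"uchi quintuples}, preprint,
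  arXiv:2612.33538, 2026.
\bibitem[Ca]{Ca} J.~W.~S.~Cassels, \emph{An Introduction to Diophantine Approximation}, Cambridge
  University Press, 1957.
\bibitem[C]{C} G.~V.~Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an ineffective
  measure with the best possible exponent}, arXiv:2611.30820, 2026.
\bibitem[L]{L} G.~V.~Chudnovsky, \emph{Irrationality exponents of logarithmic numbers: Values,
  quotients, and graded approximation}, arXiv:2610.28079, 2026.
\bibitem[G]{G} G.~V.~Chudnovsky, \emph{Logarithms of algebraic numbers: the irrationality exponent and
  the rank of conjugate ratios}, arXiv:2611.35134, 2026.
\bibitem[CC]{CC} G.~V.~Chudnovsky and D.~V.~Chudnovsky, \emph{Linear forms in logarithms of algebraic
  numbers and the rank of conjugate tuples}, arXiv:2611.39117, 2026.
\bibitem[Dy]{Dy} F.~J.~Dyson, \emph{The approximation to algebraic numbers by rationals}, Acta Math.
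  \textbf{79} (1947), 225--240.
\bibitem[HW]{HW} G.~H.~Hardy and E.~M.~Wright, \emph{An Introduction to the Theory of Numbers}, 5th ed.,
  Oxford University Press, 1979.
\bibitem[LJZ]{LJZ} J.~Liu, K.~Jiang and P.~Zhang, \emph{Irrationality exponents of logarithms of
  positive rational numbers}, arXiv:2610.10192, 2026.
\bibitem[OAI]{OAI} OpenAI, \emph{The irrationality exponent of $\pi$ is $2$}, preprint, September 24,
  2026, \url{https://github.com/openai/math}.
\bibitem[Ph]{Ph} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs},
  Bull. Soc. Math. France \textbf{114} (1986), 355--383.
\bibitem[Ro]{Ro} K.~F.~Roth, \emph{Rational approximations to algebraic numbers}, Mathematika
  \textbf{2} (1955), 1--20.
\bibitem[Wa]{Wa} M.~Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent.
  Math. \textbf{63} (1981), 97--127.
\end{thebibliography}
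\end{document}
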